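# Polarized hyperkähler fourfolds of degree seventy and ten points in $\mathbf P^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe a general polarized hyperkähler fourfold of $K3^{[2]}$-type, of degree $70$ and divisibility $2$, as a variety of decompositions of a trivector in ten variables. The ten summands are attached to ten points of $\mathbf P^3$. Consequently the moduli space of these fourfolds is unirational. For the proof we specialize the trivector to the Cartan form of $\mathfrak{so}_5$, where the fourfold becomes the Hilbert square of a K3 surface of genus $22$.

## 1. Introduction

Polarized hyperkähler fourfolds of $K3^{[2]}$-type with Beauville–Bogomolov degree $2d$ and divisibility $\gamma$ are parametrized, when they exist, by an irreducible $20$-dimensional variety $\mathcal M_{2d}^{(\gamma)}$ [Apo14]. Our purpose is to describe the general member of $\mathcal M_{70}^{(2)}$.

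For K3 surfaces such descriptions are the subject of Mukai's program. Recent instances are genus $13$, by Kanemitsu and Mukai [KM23], and genera $15$ and $21$, by Meng [Men26a, Men26b]. For fourfolds of $K3^{[2]}$-type, the unirational locally complete families that we know in the literature have $(2d,\gamma)=(6,2)$ [BD85], $(38,2)$ [IR01], $(2,1)$ [OG06] and $(22,2)$ [DV10]. See [PRORS26] for degrees $4$ and $6$, and [GRS26] for Kummer type. On the other side, $\mathcal M^{(2)}_{8t-2}$ is of general type for $t=10$ and $t\ge12$ [BBBF]. Our case is $t=9$.

A variety may be described as a zero locus in a fixed ambient space, or as the set of decompositions of a tensor. The second method gives K3 surfaces of genus $20$ [Muk92] and the fourfolds of [IR01] as varieties of sums of ten powers. We use it with sums of ten Jacobians.

Fix vector spaces $U$ and $W$ of dimensions $10$ and $4$. We call $\xi\colon U\to S^3W$ *admissible* if it is an isomorphism onto $H^0(I_Z(3))$, where $Z\subset\mathbf P^3=\mathbf P(W)$ is a curvilinear scheme of length $10$ lying on no quadric. The dual of the Jacobian map
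$$\textstyle\bigwedge^3U\to H^0\big(Z,\det(I_Z/I_Z^2(3))\big)$$
has a $10$-dimensional image $\Lambda_\xi\subset\bigwedge^3U^\vee$. If $Z=\{p_1,\dots,p_{10}\}$ is reduced, then $\sigma\in\Lambda_\xi$ means that
$$\sigma(f_1,f_2,f_3)=\sum_{i=1}^{10}\lambda_i\,(df_1\wedge df_2\wedge df_3)(p_i)$$
for some $\lambda_i$. Let $\mathcal C=\mathbf P_*(\operatorname{Hom}(U,S^3W))/\!/SL(W)$, with the ample class $h=\mathcal O(4)$, and put
$$X_\sigma=\{[\xi]\in\mathcal C\mid \xi\text{ is admissible and }\sigma\in\Lambda_\xi\}.$$

**Theorem 1.1 (Fourfolds of degree 70 in $\mathcal C$).** *Let $\sigma\in\bigwedge^3U^\vee$ be general. Then $X_\sigma$ is nonempty and smooth of pure dimension four. Let $X$ be the normalization of the closure in $\mathcal C$ of any connected component of $X_\sigma$. Then the following hold:*

1. *$X$ is a smooth hyperkähler fourfold of $K3^{[2]}$-type, and the complement of the component in $X$ has codimension at least two.*
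2. *$h|_X$ is a primitive polarization of degree $70$ and divisibility $2$.*

**Theorem 1.2 (Completeness of the family).** *A general member of $\mathcal M_{70}^{(2)}$ is obtained as in Theorem 1.1.*

**Corollary 1.3.** *The moduli space $\mathcal M_{70}^{(2)}$ is unirational, and so is the moduli space of these fourfolds with a marked point.*

**Remark 1.4.** The trivector $\sigma$ also defines a Debarre–Voisin fourfold, of degree $22$. Ours is related to it as the fourfold of [IR01] is to the variety of lines on a cubic. We do not determine the number of components of $X_\sigma$, nor whether $X_\sigma$ is already compact.

### 1.1. Example

Let $V$ be a $5$-dimensional quadratic space with orthonormal basis $e_i$. Identify $V=V^\vee$ and $U=U^\vee=\mathfrak{so}(V)$, with basis $e_{ij}=e_i\wedge e_j$. Take five linear forms $\ell_i$ in general position with $\sum\ell_i=0$, and a skew matrix $(c_{ij})$ with nonzero entries off the diagonal. Then
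$$\xi=\sum_{i<j}c_{ij}\Big(\prod_{k\ne i,j}\ell_k\Big)e_{ij}\tag{1.1}$$
is admissible, and $Z$ consists of the vertices $p_{ijk}$ of a pentahedron. The space $\Lambda_\xi$ contains the Cartan form
$$\sigma_0=\sum_{i<j<k}e_{ij}\wedge e_{jk}\wedge e_{ki}.$$

We shall find the limit of $X_\sigma$ as $\sigma\to\sigma_0$ by means of an excess bundle. This method, and the use of $\sigma_0$, come from the study of Debarre–Voisin fourfolds in [DHOV20], where the limit is related to a sextic K3 surface. Here the surface has genus $22$. The degree $70$ was suggested by the numerical invariants of O'Grady's rigid bundles [OG22].

### 1.2. Organization of the paper

In Section 2 we study the union of all $X_\sigma$ and the example above. In Section 3 we construct the K3 surfaces, and in Section 4 we attach ten points of $\mathbf P^3$ to a pair of their points. Section 5 identifies the excess bundle. The main theorems are proved in Section 6.

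### 1.3. Notation and conventions

The ground field is $\mathbf C$.

- An open set is *big* if its complement has codimension at least two.
- On a Hilbert square, $2\delta$ is the class of the divisor of nonreduced schemes.
- $\Gamma\subset S^3V$ is the $30$-dimensional space of harmonic cubics. We identify it with the space of cubics on the isotropic quadric.
- $r\colon\bigwedge^3U^\vee\to\Gamma$ evaluates a trivector on the $3$-planes $v\wedge v^\perp$, for $v$ isotropic.

These $3$-planes are abelian subalgebras, so $r$ kills $\mathfrak{gl}(U)\sigma_0$. The stabilizer of $\sigma_0$ has Lie algebra $\mathfrak{so}(V)$ (see [DHOV20]). Hence $\ker r=\mathfrak{gl}(U)\sigma_0$, of dimension $90$.

## 2. Ten points in $\mathbf P^3$ and the preliminary example

If $Z$ has length $10$ and lies on no quadric, then $I_Z(3)$ is $0$-regular and has a linear resolution. The tensor cube of this resolution is exact off $Z$, so $U^{\otimes3}\to H^0(I_Z(3)^{\otimes3})$ is surjective. For curvilinear $Z$ we have $\bigwedge^3I_Z=\det(I_Z/I_Z^2)$. Taking alternating parts gives $\dim\Lambda_\xi=10$.

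Admissible maps form a $GL(U)$-torsor over a smooth irreducible $30$-dimensional open subset of the Hilbert scheme. They are stable, since a general cubic through $Z$ is smooth. The rational map given by $\xi$ has linear fibers, and is generically finite because $27-10>0$. So it is birational onto its image, and the stabilizer of $\xi$ in $GL(W)$ is $\mu_3$. Therefore
$$\textstyle\mathcal X=\{([\xi],\sigma)\mid\xi\text{ admissible},\ \sigma\in\Lambda_\xi\}\subset\mathcal C\times\bigwedge^3U^\vee$$
is a smooth, locally closed, unirational variety of dimension $124$. The $X_\sigma$ are the fibers of the projection $\Psi\colon\mathcal X\to\bigwedge^3U^\vee$.

Let $\pi$ be the projection from the universal scheme $\mathcal Z$. By duality $\Lambda=\pi_*\mathcal L$, where $\mathcal L=\omega_\pi\otimes\det(I/I^2(3))^{-1}$.

**Proposition 2.1 (Divisor classes).** *The group $\operatorname{Pic}(\mathcal X)_{\mathbf Q}$ has rank at most one. The classes $K_{\mathcal X}$ and $\operatorname{Nm}\mathcal L$ vanish in it.*

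*Proof.* The group is generated by $w=c_1(W)$, $\theta=\operatorname{Nm}\mathcal O(1)$ and $\beta=-c_1(\pi_*\mathcal O)$. The isomorphisms $\pi_*\mathcal O(2)=S^2W$ and $\pi_*\mathcal O(3)=S^3W/U$ give $2\theta-\beta=5w$ and $3\theta-\beta=15w$. Hence $\theta=10w$ and $\beta=15w$.

The normal bundle satisfies $\operatorname{Nm}\det N_{\mathcal Z}=2\beta+4\theta-10w=60w$. Thus $c_1(\pi_*N_{\mathcal Z})=15w$ and $\operatorname{Nm}\mathcal L=2\beta+60w-9\theta=0$. So $c_1(\Lambda)=-15w$, and $-K_{\mathcal X}=c_1(\pi_*N_{\mathcal Z})+c_1(\Lambda)=0$. ∎

**Lemma 2.2.** *Assume that $\dim W\cdot\xi(U)\le25$ and that $U\to S^3(W/\ell)$ is bijective for some $\ell\in W$. Then $\dim W\cdot\xi(U)=25$, and $\xi(U)=H^0(I_Z(3))$ for a scheme $Z$ of length $10$ on no quadric.*

*Proof.* The linear syzygies of $\xi$ form a space of dimension at least $15$, which injects into the space of linear syzygies of $S^3(W/\ell)$. The latter has dimension $15$ and generates all syzygies of $S^3(W/\ell)$. So all syzygies lift, and $\ell$ is a nonzerodivisor modulo $\xi(U)$. The quotient ring is Cohen–Macaulay with $h$-vector $(1,3,6)$. ∎

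**Lemma 2.3 (The pentahedron).** *Let $\xi$ be as in (1.1), with $c$ general. Then $d\Psi$ has rank at least $99$ at $([\xi],\sigma_0)$.*

*Proof.* The image contains $\ker r$, so it suffices to show that $r\circ d\Psi$ has rank at least $9$. Let $w_{ad}\in\Gamma$ be the product of the three coordinates with index different from $a,d$. The map $r$ kills each summand of $\sigma_0$. Up to a common constant,
$$r(e_{ab}\wedge e_{bc}\wedge e_{cd})=\operatorname{sgn}(a,b,c,d,m)\,w_{ad},\qquad\{a,b,c,d,m\}=\{1,\dots,5\}.$$

Move $p_{123}$ to $\ell_1=\ell_2=0$, $\ell_3=\eta$, $\ell_4=1$, where $\eta^2=0$. Then $\xi$ changes by $-\eta c_{12}\ell_4^2\ell_5\,e_{12}$. The $3$-plane $\operatorname{im}d\xi$ at $p_{123}$ becomes
$$\langle e_{12},\ e_1\wedge(e_3+\eta u_1),\ e_2\wedge(e_3+\eta u_2)\rangle,\qquad u_a=(c_{a4}e_4-c_{a5}e_5)/c_{a3}.$$
At $p_{135}$ the vector $e_{13}$ becomes $e_{13}+\eta(c_{12}/c_{13})e_{12}$, and symmetrically at $p_{235}$. The other $3$-planes do not move. The resulting element of $\Gamma$ is $\rho_2-\rho_1$, where $\rho_a=\sum_{d\ne3}(c_{ad}/c_{a3})w_{3d}$.

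Let $\kappa$ span $\ker c$. The four vectors $\rho_a$ with $a\ne3$ are independent, and their differences span $\{\sum z_dw_{3d}\mid\sum z_d\kappa_d=0\}$. The same holds with any index in place of $3$. Thus the image contains all differences of the ten vectors $w_{ad}/\kappa_a\kappa_d$. ∎

## 3. K3 surfaces of genus twenty-two

### 3.1. A vector bundle on a Fano twelvefold

Let $E$ be a plane with symplectic form $\langle\ ,\ \rangle$. Then $E\otimes V$ has a symplectic form $\omega$; let $LG$ be its Lagrangian Grassmannian. We regard $k\in E\otimes V$ as a map $V\to E$.

A basis $x,y$ of $E$ gives a chart $L=\{x\otimes v+y\otimes Av\}$, with $A$ symmetric. A change of basis acts on $A$ by a Möbius transformation, and these charts cover $LG$ outside codimension three. Tensors $s\otimes v\in L$ correspond to eigenvectors $v$ of $A$. We call $L$ *cyclic* if it lies in a chart and the eigenspaces of $A$ are lines. This is a big open condition.

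By the Hilbert–Mumford criterion, $L$ is $SL(E)$-stable if $\dim L\cap(s\otimes V)\le2$ for all $s$, and is unstable otherwise. A Lagrangian fixed by a nontrivial semisimple element of $PGL(E)$ is unstable. Hence $Y=LG/\!/SL(E)$ is smooth of dimension $12$. We have
$$\operatorname{Pic}Y=\mathbf ZH,\quad H=\mathcal O(2),\quad -K_Y=3H,\quad T_Y=S^2L^\vee/\mathfrak{sl}(E),$$
where $\mathfrak{sl}(E)$ is spanned by $1,A,A^2$. The bundles $\mathcal E=E\otimes\mathcal O(1)$ and $\mathcal F=L\otimes\mathcal O(1)$ descend to $Y$.

Put $Q_{kk'}(v)=\langle k(v),k'(v)\rangle$. Define two maps on $\bigwedge^2L\otimes V$ by
$$\mu(k\wedge k'\otimes u)=Q_{kk'}u\in S^3V,\qquad\iota(k\wedge k'\otimes u)=k\otimes k'(u)-k'\otimes k(u)\in L\otimes E.$$
A functional $\nu$ on $S^3V$ kills $\mu(\ker\iota)$ if and only if, for some $\varphi\colon L\to E$,
$$\nu(Q_{kk'}u)=\langle\varphi k,k'(u)\rangle-\langle\varphi k',k(u)\rangle.\tag{3.1}$$
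If $\nu=0$ and $\varphi k'\ne0$, then $\ker\varphi\subset\varphi k'\otimes V$, contrary to stability. So $\iota$ is surjective.

The multiples of the quadratic form solve (3.1), with $\varphi k=k(v)$ for some $v\in V$. We call these solutions *trivial*. It follows that $\mu(\ker\iota)\subset\Gamma$, and we set $N=(\Gamma\otimes\mathcal O_Y)/\mu(\ker\iota)$.

**Lemma 3.1.** *The sheaf $N$ is locally free of rank $10$. Equivariantly,*
$$\textstyle[N]=[\Gamma]+[L\otimes E]-[\bigwedge^2L\otimes V]+[\bigwedge^3L\otimes E].\tag{3.2}$$
*In particular $\det N=-K_Y$.*

*Proof.* For cyclic $L$, the minors $Q_{kk'}$ define a finite scheme. The Eagon–Northcott complex gives $\ker\mu=\bigwedge^3L\otimes E$. This lies in $\ker\iota$ because $L$ is Lagrangian, so $\dim N_L=10$. If $N$ is locally free, the identification of the kernel extends from this big open set to $Y$, and (3.2) follows. It remains to compute $\dim N_L$ at points fixed by a Borel subgroup of $SO(V)$.

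Take a hyperbolic basis $v_{\pm1},v_{\pm2},v_0$ of weights $\pm a,\pm b,0$, and put $V_3=\langle v_2,v_0,v_{-2}\rangle$. A fixed $L$ is preserved by the graph of a homomorphism from the Borel subgroup to $PGL(E)$. This homomorphism kills $v_1\wedge v_2$, $v_1\wedge v_0$, and at least one of the simple root vectors $v_1\wedge v_{-2}$, $v_2\wedge v_0$.

Suppose that $k(v_1)=s\ne0$ for some $k\in L$. Applying $(v_1\wedge v_0)^2$ gives $s\otimes v_1\in L$. If $v_1\wedge v_{-2}$ is killed, then $s\otimes u-k(u)\otimes v_1\in L$ for all $u\in V_3$, and $L$ is unstable. Otherwise $E$ has weights $\pm(a-b)/2$. Separating weights in $s\otimes v_0-k(v_0)\otimes v_1$ gives $s\otimes v_0\in L$, and then $s\otimes v_2\in L$. Again $L$ is unstable.

Hence $L=(E\otimes v_1)\oplus L'$ with $L'\subset E\otimes V_3$. By stability, $L'$ is the graph of a cyclic $3\times3$ matrix. Let $R$ be the kernel of the contraction $E\otimes L'\to V_3$, and apply (3.1) to $R\subset(E\otimes v_1)\wedge L'$.

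Taking $u=v_{-1}$ shows that $\varphi|_{L'}$ is evaluation at a vector of $V_3$. Taking $u\in V_3$ shows that the endomorphism $s\mapsto\varphi(s\otimes v_1)$ of $E$ preserves $R$. It is scalar, since a cyclic $3\times3$ matrix satisfies no quadratic equation. So $\varphi=0$ modulo trivial solutions.

The ideal of minors is generated by $v_1^2$, $v_1V_3$ and three quadrics defining a scheme of length three in a plane. It has colength $11$ in degree three. Exactly one line of trivial solutions has $\varphi=0$, so $\dim N_L=10$. ∎

### 3.2. The zero loci

We write $(r,k,s)$ for a Mukai vector $(r,kH,s)$ and call $k/r$ its slope. Stability means slope stability. When $H^2=42$, a stable sheaf satisfies Mukai's inequality [Muk87]:
$$rs\le21k^2+1.\tag{3.3}$$
Arguments of the kind used below go back to [Muk87] and [Yos99]. They are applied to Kronecker modules in [Men26b].

**Proposition 3.2.** *For general $F\in\Gamma$, the zero locus of $F$ as a section of $N$ consists of two K3 surfaces. Each is a general polarized K3 surface $(S,H)$ of genus $22$. The restrictions of $\mathcal E$ and $\mathcal F$ are stable, with Mukai vectors $(2,1,11)$ and $(5,2,17)$.*

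*Proof.* By Bertini's theorem and adjunction, the zero locus is smooth with trivial canonical bundle, and is transversal to the strata of $Y$ given by Jordan type. The universal zero locus is a projective bundle over $Y$. Therefore monodromy permutes the components transitively. Moreover, a subsheaf canonically attached to a general component has $c_1\in\mathbf ZH$.

*Step 1: numerical invariants.* We use localization for the maximal torus of $SO(V)$. At a fixed point, $L$ is graded for some weights $\pm z$ on $x,y\in E$. If $L$ contains a tensor $s\otimes v_0$, then evaluation at $v_0$ belongs to $N_L^\vee$. An invariant section of $N$ is then nonzero at $L$, so such points contribute nothing.

Otherwise $E\otimes v_0$ shares a weight with its complement. Up to the Weyl group, $z=b/2$ and $L=L'\oplus L''$. Here $L'\subset E\otimes V_3$ has weights $\frac32b,\pm\frac12b$ and is unique up to the torus of $SL(E)$. The summand $L''$ is $y\otimes\langle v_1,v_{-1}\rangle$ or $E\otimes v_1$.

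In the first case, (3.2) gives the weights $\pm a,\pm3a,2b,b,0,-b,-2b,-3b$ for $N$, and the contribution is zero. The second case gives one orbit of eight points. The weights of the duals there are as follows.

| Bundle | Weights |
|---|---|
| $N^\vee$ | $3a;\ 2a,\ 2a\pm b;\ a,\ a+b,\ a+2b;\ b,\ 2b,\ 3b$ |
| $T_Y^\vee$ | $2a,\ 2a\pm b;\ a-b,\ a,\ a,\ a+b,\ a+b,\ a+2b;\ b,\ 2b,\ 3b$ |

The ratio of Euler classes is $3/(a^2-b^2)$. So a class restricting to $c_1a^2+c_2ab+c_3b^2$ has degree $12(c_1-c_3)$ on the zero locus. The classes $H^2$, $\operatorname{ch}_2E$, $\operatorname{ch}_2L$ restrict to $(4a+3b)^2$, $b^2/4$, $a^2+13b^2/8$. Their degrees are $84$, $-3$, $-15/2$.

By (3.2), the tangent bundle of the zero locus has $\operatorname{ch}_2=14\operatorname{ch}_2L-19\operatorname{ch}_2E=-48$. Hence there are two K3 components. On each,
$$H^2=42,\qquad\operatorname{ch}_2E=-3/2,\qquad\operatorname{ch}_2L=-15/4.$$
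This gives the Mukai vectors.

*Step 2: stability.* If $\mathcal E$ is not semistable, then $E$ has a line subsheaf $s$ of class $eH$ with $e\ge1/2$. The kernel of $L\to(E/s)\otimes V$ is zero or of the form $s\otimes\ell$ with $\ell\subset V\otimes\mathcal O$ of rank one. In the latter case the image lies in $(E/s)\otimes\ell^\perp$. Comparing degrees gives $-1/2\le-5e$ or $-1/2\le-3e$, which are both false.

If $\mathcal E$ is strictly semistable, a destabilizing line bundle $D$ has $D\cdot H=21$, so it is not canonical. Then $\mathcal E$ splits, and $c_2(\mathcal E)=12$ gives $D^2=9$. This is impossible in an even lattice.

A maximal destabilizing subsheaf of $\mathcal F\subset\mathcal E\otimes V$ would have slope $1/2$. Then $E\otimes v\subset L$ for some $v\ne0$, which is false at a general point. So $\mathcal F$ is semistable, and it is stable since $5\nmid84$.

*Step 3: moduli.* We have $V\subset\operatorname{Hom}(\mathcal F,\mathcal E)$. This space has dimension $5+m$, where $m=\dim\operatorname{Ext}^1(\mathcal E,\mathcal F)$. The surface $(S,H)$ determines the spherical bundles $\mathcal E$ and $\mathcal F$. We claim that the subspace $V$ then determines the quadratic form and $F$, up to scalars.

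The eigenvectors form a five-sheeted cover of $S$, the zero locus of a section of $L^\vee(1,1)$ on $\mathbf P(E)\times\mathbf P(V)$ over $S$. Its degree in $\mathbf P(V)$ is $10\operatorname{ch}_2E+3c_2(L)=12$. Its components are conjugate, so their number divides $5$ and $12$, and it is irreducible.

Its image lies in the smooth cubic $F=0$, where it is cut out by a form of degree dividing $4$. It lies on no quadric, since a quadric would give a section of the semistable bundle $\bigwedge^2L$ of negative slope. So the image has degree $12$ and lies on a unique cubic. Being irreducible and nondegenerate, it also determines the form for which all $A$ are symmetric. The claim follows. Thus our surfaces have at least $19-5m$ moduli.

Suppose that $m>0$, and consider the universal extension $0\to\mathcal F\to G\to\mathcal E^m\to0$. Since $\operatorname{Hom}(\mathcal E,G)=\operatorname{Hom}(G,\mathcal F)=0$, its Harder–Narasimhan factors have slopes strictly between $2/5$ and $1/2$. Each has $r-2k\ge1$, while $G$ has $r-2k=1$. So $G$ is semistable.

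The same reasoning, applied to the socle and its multiplicities, shows that $G$ is a sum of distinct stable bundles. Hence $m^2+5m+1=\frac12\chi(G,G)\le\operatorname{rk}G=2m+5$. So $m=1$, and $G$ is a sum of seven line bundles with orthogonal Mukai vectors. The Picard number is then at least $7$, which is incompatible with $14$ moduli. Therefore $m=0$. ∎

From now on $F$ is very general, $S$ is one of the two surfaces, and $X_0=S^{[2]}$. In particular $\operatorname{Pic}S=\mathbf ZH$.

We represent a point of $Y^{[2]}$ in a chart by $(A,B)$ with $B=A+\varepsilon C$. The value $\varepsilon=0$ means the tangent vector $C$ at $A$. A *common eigenvector* is one for $A$ and $C$.

**Lemma 3.3.** *The following hold:*

1. *Every point of $S$ is cyclic.*
2. *No point of $X_0$ has a common eigenvector.*
3. *For distinct points $L_1,L_2$ of $S$ and $p\in GL(E)$, we have $\dim(pL_1\cap L_2)\le2$. A matrix $C$ representing a nonzero tangent vector of $S$ has corank at most $2$.*

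*Proof.* A failure of (1), (2) or (3) gives, respectively, a map
$$\mathcal F^2\to\mathcal E,\qquad\mathcal F\to\mathcal E,\qquad\mathcal F^3\to\mathcal E^2$$
whose cokernel has a quotient of length $1$, $2$ or $2$. The first two maps are defined by the eigenvectors in $V\subset\operatorname{Hom}(\mathcal F,\mathcal E)$. The third is defined by a $3$-dimensional subspace of $L_1\subset E\otimes V$.

By stability, and by (1) in the last case, the cokernel has finite length $l$. The kernel has Mukai vector $(8,3,23+l)$, $(3,1,6+l)$ or $(11,4,29+l)$, and its subsheaves have slope less than $2/5$. So it is stable, except that in the last case it may have stable factors of types $(8,3,*)$ and $(3,1,*)$. Now (3.3) gives $l\le0$, $l\le1$ and $l\le1$ respectively, a contradiction. ∎

## 4. Ten points attached to a pair of Lagrangian subspaces

### 4.1. The cubics

Let $\mathbf P^3=\mathbf P_*(\operatorname{End}E)$. We call $\det p=0$ the *boundary* and its complement the *interior*. For $L_1,L_2\in LG$, the pairing $\omega(pk,k')$ on $L_1\times L_2$ has matrix
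$$M=x_0+x_1A+x_2B+x_3AB.$$
For $x_3=1$ we write $M=(A-s)(B-t)+z$, where $z=\det p$. Put $\Omega=[A,B]$, $\tau=\det M$, $J=\operatorname{adj}M$ and
$$\xi=\tau\,M^{-1}\,\Omega\,{}^tM^{-1}.$$
This is a skew matrix of cubic forms. Indeed, if $*$ identifies $2$-forms with $3$-vectors, then $\xi^*=(\bigwedge^3{}^tM)\Omega^*$.

Write $\operatorname{sk}G={}^tG-G$. The matrices $J(A-s)$ and $(B-t)J$ are symmetric, and $(B-t)J(A-s)=\tau-z\,{}^tJ$. Hence
$$\operatorname{sk}J=x_3\xi,\quad\operatorname{sk}(JA)=-x_2\xi,\quad\operatorname{sk}(BJ)=-x_1\xi,\quad\operatorname{sk}(BJA)=x_0\xi.\tag{4.1}$$
The same identities show that the derivative of $\tau$, when $L_2$ is rotated by $G\in\mathfrak{so}(V)$, is $-\det p\cdot\operatorname{tr}(\xi G)$. So $\xi$ is independent of the charts. It is an equivariant section of $\operatorname{Hom}(U,S^3W)\otimes\mathcal O(1,1)$.

Its Pfaffians factor as
$$\xi\wedge\xi=\tau\, n,\qquad n={}^tM(\Omega\wedge\Omega),\tag{4.2}$$
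where $n$ is a section of $V\otimes W\otimes\mathcal O(1,1)$.

Near the diagonal we use the same definition of $\xi$, but with
$$M=x_0+x_1A+x_2C+x_3AB,\qquad\Omega=[A,C].\tag{4.3}$$
This divides $\xi$ by $\varepsilon$ and makes a change of coordinates of determinant $\varepsilon$. An invariant of degree $4k$ is therefore divided by $\varepsilon^{7k}$. We obtain a rational map $j\colon Y^{[2]}\dashrightarrow\mathcal C$. Where $\xi$ is semistable,
$$j^*h=2H-7\delta.\tag{4.4}$$

**Proposition 4.1.** *On a big open subset of $Y^{[2]}$, the map $\xi$ is admissible and $\sigma_0\in\Lambda_\xi$. The closure of the image of $j$ contains the maps (1.1).*

*Proof.* Take $A$ diagonal and let $C$ tend linearly to a general diagonal matrix. After rescaling, $\xi$ tends to a general map (1.1), both for $\varepsilon=0$ and for general $\varepsilon$. By (4.1), $\dim W\cdot\xi(U)\le25$. So Lemma 2.2 shows that $\xi$ is admissible at a general point and at a general nonreduced point.

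It remains to work on $LG\times LG$. Wherever Lemma 2.2 applies, the entries of $J$ span $W\cdot\xi(U)$. Thus $Z$ is the scheme where $M$ has corank at least two.

Fix a general $L_1$, and let $L_2$ move in a general line $\{L_2\supset L_0\}$, where $\dim L_0=4$. The $5\times4$ submatrix of $M$ drops rank along a reduced curve of degree $10$ with no boundary component. This curve is swept out by the schemes $Z$. Its components are conjugate under monodromy, so the parameter of the line is nonconstant on each.

Hence, for a general plane $\ell$, the determinant of $U\to S^3(W/\ell)$ has ten distinct zeros on the line, all moving with $\ell$. It has degree $10$, so it has no fixed zero. By symmetry, Lemma 2.2 applies on a big open set.

In the interior, $\mathcal Z$ is smooth outside codimension three, by homogeneity. On the boundary it has one irreducible divisor. There $M=AB$ after translation, and $Ae=Be'=0$ with $(e,e')=0$. Choose $u\perp e'$ and $u'\perp e$ with $Bu=e$ and $Au'=e'$. The left and right kernels of $M$ are $\langle e,u'\rangle$ and $\langle e',u\rangle$. The restrictions of $1,A,B$ to them are independent when $(e,e)(e',e')(u,u')\ne0$. So $\pi$ is étale at the general point of this divisor. It follows that $\mathcal Z$ is smooth in codimension one, and $Z$ is curvilinear on a big open set.

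At an interior point of corank two, let $K=L_1\cap p^{-1}L_2$. The rule $kk'\mapsto(G\mapsto\omega(Gk,k'))$ defines
$$t_K\colon S^2K\to U^\vee,\qquad g_K\colon S^2K\to\mathfrak{sl}(E)^\vee.$$
Locally, $\tau$ is a unit times the determinant of a symmetric $2\times2$ matrix whose derivatives are these forms. So the image of $d\xi$ is $t_K(S^2K)$, and the ramification divisor is $\det g_K=0$. Therefore $\bigwedge^3t_K/\det g_K$ generates $\mathcal L\subset\omega_\pi\otimes\bigwedge^3U^\vee$ in the interior.

Since $\operatorname{Nm}\mathcal L=0$, this section has no zero or pole along the boundary divisor either. Its trace is a nonzero regular map from a big open set to $\bigwedge^3U^\vee$, with values in $\Lambda_\xi$. It is constant and $SO(V)$-invariant, hence a multiple of $\sigma_0$. ∎

The proof also shows that $\Lambda\simeq\pi_*\mathcal O_{\mathcal Z}$ on a big open subset of $LG\times LG$. We now regard $j$ also as a rational map to $\Psi^{-1}(\sigma_0)$.

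### 4.2. Restriction to the Hilbert square

**Proposition 4.2.** *The map $\xi$ is semistable at every point of $X_0$. Hence $j\colon X_0\to\mathcal C$ is a morphism.*

*Proof.* Suppose that all monomials in $\xi$ have positive weight for weights $r_0\le\dots\le r_3$ with sum zero. If $2r_0+r_3\le0$, the cubics have a common singular point. Otherwise $r_2<0$, and they have a common linear factor. We exclude both. By Lemma 3.3, $M$ has corank at most two everywhere.

*Reduced points.* Suppose that $c$, $cA$, $Bc$ and $BcA$ are symmetric. Then $A$ and $B$ preserve $\operatorname{im}c$ and commute on it, so $c=0$. Thus (4.1) shows that the entries of $J$ span $W\cdot\xi(U)$. Their zero set meets the boundary in a finite set, so it contains no plane.

At a common singular point, $K=\ker M$ and $K'=\ker{}^tM$ are planes with $(K'+AK')\perp(K+BK)$. One of these two sums is a plane, so by symmetry we may assume $BK\subset K$. Let $b$ be an eigenvalue of $B|_K$. Its eigenvector is not an eigenvector of $A$, which forces $M=(x_2+x_3A)(B-b)$. Then the nonzero space $(B-b)K$ contains a common eigenvector, a contradiction.

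*Nonreduced points, $x_2\ne0$.* Now $M$ is symmetric and $x_2\xi=[J,A]$. The space $K=\ker M$ contains no eigenvector of $A$. So $\xi\ne0$ where the corank is at most one. In corank two, the derivatives of $J$ have image in $K$. At a common singular point they commute with $A$, and hence vanish. Then $K+AK$ is isotropic, so $AK\subset K$, a contradiction.

The corank two locus meets $x_2=0$ in a finite set, and $\xi(1,0,0,0)=\Omega\ne0$. So there is no common linear factor.

*Nonreduced points, $x_2=0$.* Here $K$ is $A$-invariant. At a common singular point we find an eigenvector $e$ of $A$ with $\Omega e=0$; by cyclicity it is a common eigenvector. In corank one, $(\bigwedge^3M)\Omega^*=0$ gives $\Omega K=0$.

In corank two it gives $\Omega^*=k_1\wedge\omega_1+k_2\wedge\omega_2$, where $k_1,k_2$ span $K$. Let $K_0$ be the common radical of $1,A,A^2,C$ on $K$. The vanishing of the derivatives gives $\sum k_a\otimes\omega_a\in K_0\otimes\bigwedge^2(V/K)$. So it suffices to show that $K_0$ lies in an eigenline of $A|_K$.

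This is clear unless $K$ is isotropic. Since $S$ has no point with a fourfold eigenvalue, $K$ is then spanned by eigenvectors $e,e'$ for two double eigenvalues. From $\Omega|_K=0$ we get $(e,Ce')=0$. The numbers $(e,Ce)$ and $(e',Ce')$ are the derivatives of equations of the two branches of the discriminant. By transversality they do not both vanish, and the assertion follows. ∎

For $\zeta\in Y^{[2]}$, let $\operatorname{ev}\colon\Gamma\to N^{[2]}_\zeta=H^0(\zeta,N)$ be the evaluation map.

**Lemma 4.3.** *Assume that $\Omega=[A,C]$ has rank four and that there is no common eigenvector. If $\varepsilon=0$, assume also that $A$ has distinct eigenvalues. Then $\operatorname{ev}$ is surjective.*

*Proof.* Otherwise a nontrivial symmetric trilinear form $\nu$ solves (3.1) along $\zeta$. After subtracting a trivial solution, there are linear forms $\gamma,\gamma',\alpha$ with
$$\begin{aligned}
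g(x,y,z)&:=\nu(Ax,y,z)-\nu(x,Ay,z)=\gamma(x)(y,z)-\gamma(y)(x,z),\\
g'(x,y,z)&:=\nu(Cx,y,z)-\nu(x,Cy,z)\\
&\ =\gamma'(x)(y,z)-\gamma'(y)(x,z)+\alpha(x)(By,z)-\alpha(y)(Bx,z).
\end{aligned}$$
Expanding $g(Cx,y,z)-g(x,y,Cz)-g'(Ax,z,y)+g'(x,z,Ay)$ in both ways gives
$$\begin{aligned}
\nu(\Omega x,y,z)={}&(\gamma(Cx)-\gamma'(Ax))(y,z)+\gamma'(x)(Ay,z)-\gamma(x)(Cy,z)\\
&-\alpha(Ax)(By,z)+\alpha(x)(Ay,Bz)-\varepsilon\alpha(z)(\Omega x,y).
\end{aligned}$$
Symmetry in $y,z$ gives $\varepsilon\,\alpha\wedge\Omega=0$, so $\varepsilon\alpha=0$. Write $\nu_u$ for the matrix $\nu(u,\cdot,\cdot)$. By the first equation, $[\nu_{\Omega x},A]=\gamma(x)\Omega$ has rank at most two. Hence $\gamma=0$.

If $\varepsilon\ne0$, commuting with $C$ gives $\gamma'=0$ in the same way. Then $\nu$ is the cube of a vector in $\ker\Omega$, which is a common eigenvector.

If $\varepsilon=0$, then $\nu=\sum\nu_ie_i^3$ in an eigenbasis of $A$, with $m$ nonzero terms, say. The matrices $\nu_{\Omega x}$ span a space of dimension at least $m-1$. They lie in $\langle1,A,A^2\rangle$, so this dimension is at most $\max(m-2,0)$. Hence $m=1$ and $\Omega e_i=0$, which gives a common eigenvector. ∎

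**Proposition 4.4.** *Given a big open subset of $Y^{[2]}$, its intersection with $X_0$ is big for very general $F$. The map $\operatorname{ev}$ is surjective on a big open subset of $X_0$.*

*Proof.* The first assertion follows from the second by Bertini's theorem. By Lemmas 3.3 and 4.3, we must show that $\Omega$ has rank four on a big open subset of $X_0$.

Fix a point $L_1$ of $S$. As $L_2$ varies, the contraction $E\otimes L_2\to L_1^\vee\otimes E$ gives a map $\mathcal F^2\to\mathcal E^5$. At each point its kernel is isomorphic to $\ker[A,B]$. The image $\mathcal I$ has no quotient $\mathcal F$, since that would give a common eigenvector. So the Harder–Narasimhan slopes of $\mathcal I$ lie in $(2/5,1/2]$, and $\mathcal I$ has type $(7,3,*)$ or $(9,4,*)$.

In the first case, $\mathcal I$ and the kernel are stable. By (3.3), their Mukai vectors are $(7,3,27)$ and $(3,1,7)$, and $\mathcal I$ is saturated. The cokernel has vector $(3,2,28)$. It has no quotient $\mathcal E$, so it is stable, and it is locally free by (3.3). But its fiber at $L_1$ has dimension $5$, a contradiction.

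In the second case, the kernel is $\mathcal O_S$, generated by the section $n$ of (4.2). If $l$ is the length of the zero scheme of $n$, then $\mathcal I^{\vee\vee}$ has vector $(9,4,33+l)$. It is stable, or has stable factors of types $(2,1,*)$ and $(7,3,*)$. So $l\le5$. Thus the Pfaffians of $[A,B]$ have finitely many common zeros, and do not all vanish to order three at $L_1$. ∎

## 5. The differential of $\Psi$

Fix a general $L_1$, with $A=\operatorname{diag}(a_i)$, and let $L_2$ vary in $LG$. Differentiating $\xi$ gives a map
$$\mathcal T:=\frac{S^2L_1^\vee\oplus S^2L_2^\vee\oplus\mathfrak{gl}(W)}{\mathfrak{sl}(E)\oplus\mathfrak{sl}(E)}\longrightarrow\operatorname{Hom}(U,S^3W)\otimes\mathcal O(1),\tag{5.1}$$
and $\mathcal T\simeq\mathcal O^{25}\oplus T_{LG}$.

**Lemma 5.1.** *The map (5.1) is fiberwise injective outside codimension three. The map $j$ is an immersion on a big open subset of $Y^{[2]}$.*

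*Proof.* The following hold outside codimension three:

- (a) $\Omega$ has rank four and there is no common eigenvector.
- (b) Each $f_i(t)=(e_i,(B-t)^{-1}e_i)$ has at least three poles, counted with multiplicity.
- (c) $\sum_{k\ne i}B_{ik}^2\ne0$ for some $i$.

For (b), if $B$ has distinct eigenvalues, failure means that $e_i$ is orthogonal to three eigenvectors. On the Jordan strata of codimension one and two, failure imposes at least two and one further conditions.

Consider a vector in the kernel, with component $\alpha\in\mathfrak{gl}(W)$. By (a), the entries of $n$ have no common factor. So (4.2) shows that the total variation of $\tau$ is a multiple of $\tau$.

On the boundary, $\tau=\det(A-s)\det(B-t)$. On the line $s=a_i$, $z=0$, we have $\partial_z\tau/\partial_s\tau=-f_i$. Let $z'(s,t)$ be the restriction to the boundary of the derivative of $\det p$ along $\alpha$. It has bidegree $(2,2)$, and $z'(a_i,t)f_i(t)$ must be a polynomial. By (b), $z'=0$. So $\alpha$ preserves the boundary, and we may assume it is scalar.

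Write a dot for the variation induced by $A$ and $B$. We now have $\dot\xi=c\xi$. Also $\dot\tau=0$, because $\tau(1,0,0,0)=1$. Hence $\dot a_i=0$ and $\dot f_i=0$. On the line $s=a_i$, $\xi$ is proportional to $e_i\wedge\operatorname{adj}(B-t)e_i$, so (b) gives $\dot e_i=0$. Thus $\dot A=0$.

Evaluating $\dot\xi=c\xi$ at $(1,0,0,0)$ gives $\dot B_{ik}=cB_{ik}$ for $i\ne k$. But $f_i$ determines $B_{ii}$ and $\sum_{k\ne i}B_{ik}^2$. By (c), $c=0$ and $\dot B=0$. This proves the first assertion, and by symmetry the second off the diagonal.

Take now a general point with $\varepsilon=0$ in (4.3). By (4.2), $\xi$ determines the quintic $\tau$. The plane $x_2=0$ cuts it in the five lines $\ell_i=x_0+a_ix_1+a_i^2x_3=0$. Their ten intersections $p_{ik}$ are nodes, with tangent cones
$$(\ell_i+x_2C_{ii})(\ell_k+x_2C_{kk})-x_2^2C_{ik}^2.$$
So the lines are determined up to finitely many choices, and they give the $a_i$ up to a Möbius transformation. The values $\xi(p_{ik})$ give the lines $\mathbf Ce_i$ and the ratios of the $C_{ik}$ for $i\ne k$. The tangent cones, and the term of $\tau$ linear in $x_2$, then give the $C_{ii}$ modulo $1,a_i,a_i^2$, up to a common sign. Hence $j$ is generically finite on the divisor $\varepsilon=0$.

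Finally, $\varepsilon^2$ is a local equation of this divisor in $Y^{[2]}$. Near $p_{12}$, the $2\times2$ Schur complement of $M$ has skew part $\varepsilon$ times a unit. So the nearby critical value of a general entry of $\xi\wedge\xi$ is $\varepsilon^2$ times a unit. This critical value is a holomorphic function of $\xi$, and its vanishing is independent of coordinates. Thus $\ker dj$ is tangent to the divisor, and so is zero. ∎

In the next lemma, invariance refers to $SL(E)$ acting on $L_2$. Maps need only be defined on big open subsets of $LG$.

**Lemma 5.2.** *The following hold:*

1. *Every invariant map $\pi_*N_{\mathcal Z}\to\mathcal O$ is zero.*
2. *An invariant section of $\pi_*N_{\mathcal Z}\otimes\mathcal O(-k)$ is zero if $k>0$. If $k=0$, it is induced by a deformation of $L_1$.*

*Proof.* The interior of $\mathcal Z$ is resolved by $\widetilde{\mathcal Z}=\{(p,K,L_2)\mid pK\subset L_2\}$. This is an $LG(3,6)$-bundle over $PGL(E)\times\operatorname{Gr}(2,L_1)$. Off the exceptional divisor, $N_{\mathcal Z}=S^2K^\vee$ and $N_{\mathcal Z}^\vee\otimes\omega_\pi=S^2K^\vee(1)$.

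The divisor $\det g_K=0$ is irreducible. Indeed, it consists of the lines on a net of quadrics in $\mathbf P^4$, all of rank at least three. It is not contracted by $\pi$, because the connected cover $\pi$ must ramify in codimension one. So the only contracted divisor is the exceptional one.

Transversally, this divisor resolves the cone over the Veronese surface. Its general fiber is $\mathbf P^2$, with normal bundle $\mathcal O(-2)$. On $\mathbf P^2$, the bundle $S^2K^\vee(m)$ has no sections for $m<0$. Hence the sections in (1) and (2) extend to $\widetilde{\mathcal Z}$. Restricting to the fibers $LG(3,6)$ and using $H^0(S^2K^\vee)=S^2L_1^\vee$ gives (2).

In (1) we obtain a section $\Theta$ of $S^2K^\vee(1)$ on $\operatorname{Gr}(2,L_1)$. Where $\pi$ is étale, the map is given by a cotangent vector of $\mathbf P^3$. If $\psi\in\mathfrak{sl}(E)^\vee$ is its pullback, then $\Theta=\operatorname{adj}(g_K)\psi$.

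Pass to a general point of a boundary divisor, with $K=\langle e,u'\rangle$ as in Proposition 4.1. Use coordinates dual to $1,A,A^2$. Then $g_K(eu')=0$, and $g_K(e^2)$ is a nonzero multiple of $(1,0,0)$. The vector fields given by $A$ and $A^2$ vanish at $p$, so $\psi$ is also a multiple of $(1,0,0)$. Hence $\Theta(K)=0$.

Thus $\Theta$ vanishes on every plane containing some $e_i$. But $\Theta(k\wedge k')(k,k)$ is linear in $k'$, so $\Theta=0$. ∎

**Proposition 5.3 (The excess bundle).** *On a big open subset of $Y^{[2]}$, the following sequence of vector bundles is exact:*
$$\textstyle0\to T_{Y^{[2]}}\to j^*T_{\mathcal X}\xrightarrow{d\Psi}\bigwedge^3U^\vee\otimes\mathcal O\xrightarrow{\operatorname{ev}\circ r}N^{[2]}\to0.$$

*Proof.* Exactness at the two ends follows from Lemmas 5.1 and 4.3. We next show that the sequence is a complex.

Let $K=\langle k_1,k_2\rangle\subset L_1$ be general, and let $u_0\in V$ be killed by $k_1$ and $k_2$. Up to a constant,
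$$t_K(kk')(v\wedge u)=\langle k(v),k'(u)\rangle+\langle k'(v),k(u)\rangle.$$
This pairing of $S^2K$ with $v\wedge v^\perp$ degenerates when $Q_{k_1k_2}(v)=0$ and when $(v,u_0)=0$. So $r(\bigwedge^3t_K)$ is a multiple of $Q_{k_1k_2}u_0$, which lies in $\mu(\ker\iota)$.

Hence $\Lambda_\xi$ maps to zero in $N_{L_1}$, as does $\mathfrak{gl}(U)\sigma_0$. The composite $j^*T_{\mathcal X}\to N_{L_1}$ therefore induces a map on $\pi_*N_{\mathcal Z}$, which vanishes by Lemma 5.2(1). The same holds for $L_2$, so we have a complex.

We obtain a map of bundles of rank $100$,
$$d\colon j^*T_{\mathcal X}/T_{Y^{[2]}}\to\ker(\operatorname{ev}\circ r).$$
Both have first Chern class $-3H+10\delta$, by Proposition 2.1 and Lemma 3.1. So it suffices to show that $d$ is generically bijective. Its generic rank is at least $99$, by Lemma 2.3 and Proposition 4.1.

Suppose the rank is $99$. A general trivector $\sigma_1$, with $F=r(\sigma_1)$, gives a section of the target of $d$ over $X_0$. By Proposition 4.4 and the irreducibility of the total space of the target, this section is nonzero in the torsion-free quotient of $\operatorname{coker}d$. So $c_1(\ker d)=c_1(\operatorname{coker}d)$ has a nonnegative coefficient of $H$.

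On $\{L_1\}\times LG$ we thus get a nonzero map from $\mathcal O(k)$, with $k\ge0$, to the cokernel of (5.1). It extends to the open set of Lemma 5.1, whose complement has codimension at least three. The Borel–Weil–Bott theorem gives $H^1(LG,\mathcal T(-k))=0$. So the map lifts to an invariant variation $\dot\xi$, not in $\mathcal T(-k)$, for which $(\dot\xi,0)$ is tangent to $\mathcal X$.

By Lemma 5.2(2), after subtracting a section of $\mathcal T(-k)$ we may assume that $Z$ does not move. Then $\dot\xi=\xi\circ G$ with $G\in H^0(\mathfrak{gl}(U)\otimes\mathcal O(-k))$. So $k=0$, $G$ is constant, and $G\sigma_0$ is a section of $\Lambda$.

Since $\mathcal Z$ is irreducible, $H^0(\Lambda)=H^0(\mathcal O_{\mathcal Z})=\mathbf C\sigma_0$. Hence $G\in\mathfrak{so}(V)\oplus\mathbf C$. Then $\dot\xi$ lies in $\mathcal T$, a contradiction. ∎

## 6. Proofs of main theorems

On $X_0$ the class $h=2H-7\delta$ is primitive, of degree $4\cdot42-98=70$ and divisibility $2$. It is nef by Proposition 4.2. Its orthogonal complement in $\operatorname{Pic}X_0$ is generated by $H-6\delta$, of square $-30$. A nef class of positive square is ample unless it is orthogonal to a class of square $-2$ or $-10$ [BM14]. So $h$ is ample, and $j\colon X_0\to\mathcal C$ is finite.

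The involution $x\mapsto-x+(x,h)h/35$ is not integral on $\delta$. Therefore:

$$\text{the only isometry of }\operatorname{Pic}X_0\text{ fixing }h\text{ is the identity.}\tag{6.1}$$

An automorphism of $(X_0,h)$ acts by $\pm1$ on the transcendental lattice, which has odd rank. The sign is $+1$ because $H^2\ne2$. Since automorphisms of $X_0$ act faithfully on $H^2$ [Bea83], $\operatorname{Aut}(X_0,h)$ is trivial.

*Proof of Theorem 1.1.* Let $\sigma_1$ be very general, $F=r(\sigma_1)$ and $\sigma_t=\sigma_0+t\sigma_1$. By Proposition 4.4, Proposition 5.3 applies along a big open subset $X^\circ\subset X_0$. There $\Psi^{-1}(\sigma_0)$ is smooth of dimension $24$, and $j$ is étale onto it.

In local coordinates $(y,u)\in\mathbf C^{24}\times\mathbf C^{100}$ we have $\Psi-\sigma_0=(u,\Phi(y,u))$, with $\Phi(y,0)=0$. In the equation $\Psi=\sigma_t$, eliminate $u$ and divide the remaining twenty equations by $t$. At $t=0$ they become the section $F$ of $N^{[2]}$, whose zero scheme is locally the smooth fourfold $X_0$.

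So the closure of $\bigcup_{t\ne0}X_{\sigma_t}\times\{t\}$ in $\mathcal C\times\mathbf A^1$ is smooth over $\mathbf A^1$ along $j(X^\circ)$, and $X^\circ$ is étale over its central fiber. In particular $\Psi$ is dominant, and a general $X_\sigma$ is smooth of pure dimension four.

Let $\mathcal Y$ be the normalization of the component of this closure containing $j(X^\circ)$. The map $j$ lifts to a finite map from $X_0$ onto a component $D$ of the central fiber of $\mathcal Y$. Other components can meet $D$ only in the image of $X_0\setminus X^\circ$, which has dimension at most two. But a Cartier divisor in a normal fivefold is locally connected in dimension three [SGA2, XIII, 2.1]. Hence $D$ is a connected component of the central fiber. It is reduced and smooth in codimension one.

The map from $X_0$ to the normalization of $D$ is étale in codimension one. Since big open subsets of $X_0$ are simply connected, it is a quotient by a subgroup of $\operatorname{Aut}(X_0,h)$. Thus $X_0$ is the normalization of $D$.

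By Proposition 2.1 and adjunction, $K_{\mathcal Y}$ is torsion on a big open subset of a neighborhood of $D$. So it is $\mathbf Q$-Cartier there. We now use inversion of adjunction, as in [Kol13b]. If the normalization of $D$ with its different is klt, then $(\mathcal Y,D)$ is plt near $D$, and hence $D$ is normal [Kol13a, Theorems 4.9 and 4.16]. Here the normalization is smooth and the different is zero.

Therefore $D\simeq X_0$, and $\mathcal Y\to\mathbf A^1$ is smooth along $D$. The nearby fibers are deformations of $(X_0,h)$, and they agree with a component of $X_{\sigma_t}$ on a big open subset.

This proves the theorem for one component of a general $X_\sigma$. Since $\mathcal X$ is irreducible, monodromy permutes the components transitively. So it holds for all of them. ∎

*Proof of Theorem 1.2.* Let $\mathcal X\dashrightarrow\mathcal B\to\bigwedge^3U^\vee$ be the Stein factorization of $\Psi$, taken birationally. Theorem 1.1 gives a rational map $\mathcal B\dashrightarrow\mathcal M_{70}^{(2)}$. The closure of its image is irreducible and contains the pairs $(X_0,h)$. By Proposition 3.2 and the Torelli theorem for K3 surfaces, these pairs are dense in a divisor.

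Suppose the map is not dominant. Then the closure of its image is this divisor, and the very general $X$ has Picard lattice $\mathbf ZH\oplus\mathbf Z\delta$. Monodromy fixes $h$, so by (6.1) it fixes the whole lattice.

Consequently multiples of $H$ and $\delta$ are defined on the generic fiber over $\mathcal B$, and extend to line bundles on $\mathcal X$. They remain independent on the big open subset $X\cap\mathcal X$ of $X$. This contradicts Proposition 2.1. ∎

*Proof of Corollary 1.3.* A general point of $\mathcal X$ determines a fourfold $X$ and a point on it. By Theorem 1.2, the unirational variety $\mathcal X$ dominates both moduli spaces. ∎
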